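\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\J}{\mathscr J}
\newcommand{\M}{\mathscr M}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title{Exponential growth with trivial Poisson boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group of exponential growth on which every probability measure of finite first moment has trivial Poisson boundary. The measures need not be symmetric, and their supports need not generate the group. This settles a problem left open by Bartholdi and Erschler, who treated finitely supported measures. The group can be taken to be a residually finite torsion group on two generators, with growth rate arbitrarily close to that of the free group.
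\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set. Denote the word length of $g\in G$ by $|g|$, and write $B_G(n)=\{g\in G:\ |g|\le n\}$. The group has \emph{exponential growth} if there is $\lambda>1$ such that $|B_G(n)|\ge\lambda^n$ for all $n$. Given a probability measure $\mu$ on $G$, a function $f:G\to\mathbb R$ is \emph{harmonic} if
$$
\forall g\in G,\qquad f(g)=\sum_{x\in G}f(gx)\mu(x).
$$
We call $\mu$ \emph{Liouville} if all bounded harmonic functions are constant on the subgroup $\langle\supp\mu\rangle$; this is the same as triviality of the Poisson boundary of $\mu$. The \emph{first moment} of $\mu$ is $\sum_g|g|\mu(g)$.

The basic relation between these notions comes from the entropy theory of Avez, Derriennic, Kaimanovich and Vershik.

\begin{theorem}[\cite{Ave74,Der80,KV83}]\label{thm:avez}
If a finitely generated group carries a non-Liouville measure of finite first moment, then it has exponential growth.
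\end{theorem}

The search for a converse goes back to Kaimanovich and Vershik~\cite{KV83}. A non-Liouville measure of finite support exists on every finitely generated group that is nonamenable or contains a free semigroup on two generators. This covers all elementary amenable groups of exponential growth~\cite{Cho80}. Without a moment condition, the converse follows from a theorem of Frisch, Hartman, Tamuz and Vahidi Ferdowsi.

\begin{theorem}[\cite{FHTV19}]\label{thm:FHTV}
Every finitely generated group that is not virtually nilpotent carries a symmetric non-Liouville measure of finite entropy.
\end{theorem}

Theorem~\ref{thm:FHTV} applies to groups of intermediate growth as well, so it does not detect exponential growth. At the other extreme, Bartholdi and Erschler answered a question of~\cite{KV83} by showing that measures of finite support do not detect it either.

\begin{theorem}[\cite{BE17}]\label{thm:BE}
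There is a group of exponential growth on which all finitely supported probability measures are Liouville.
\end{theorem}

Measures of infinite support with controlled tails are known to see much more. Erschler~\cite{Ers04} and Erschler and Zheng~\cite{EZ20} used them to obtain nearly sharp lower bounds on the growth of Grigorchuk groups. In~\cite{BE17} itself, exponential growth of certain permutational wreath products is proved by exhibiting non-Liouville measures of finite first moment. What remains open after~\cite{BE17} is whether this can always be done.

\begin{question}[The converse of Theorem~\ref{thm:avez}]\label{Q:main}
Does every finitely generated group of exponential growth carry a non-Liouville measure of finite first moment?
\end{question}

It is essential here, as in Theorem~\ref{thm:BE}, that arbitrary supports are allowed. The lamplighter group over the infinite dihedral group is already Liouville for all \emph{generating} measures of finite first moment, although it contains a free semigroup.

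We show that the answer to Question~\ref{Q:main} is negative, even under a weaker moment condition. To our knowledge, Theorem~\ref{thm:BE} was the strongest earlier result in this direction. Throughout, logarithms are natural and
$$
\Phi(s)=\frac{s}{\log^2(s+8)}\qquad(s\ge0).
$$
This function is increasing and unbounded, and it is subadditive because $\Phi(s)/s$ decreases.

\begin{theorem}\label{thm:main}
For every $\e\in(0,1)$ there is a residually finite torsion group $G$, generated by two elements and their inverses, such that $|B_G(n)|\ge3^{(1-\e)n}$ for all $n$, and such that every probability measure $\mu$ on $G$ with
\begin{equation}\label{eq:moment}
\sum_{g\in G}\Phi(|g|)\mu(g)<\infty
\end{equation}
is Liouville.
\end{theorem}

The measures in Theorem~\ref{thm:main} may have infinite entropy. The theorem is a special case of a structural result, which turns a free semigroup that survives in a virtual free quotient into growth that these random walks cannot see.

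\begin{definition}[Rich virtual homomorphism]\label{def:rich}
A \emph{virtual homomorphism} of a finitely generated group $\Gamma$ is a homomorphism $\f$ defined on a subgroup $A$ of finite index in $\Gamma$. It is \emph{free} if $\f(A)$ is a free group. Given $\lambda>1$, it is \emph{$\lambda$-rich} if there are $\ell\in\N$ and $V\subseteq A\cap B_\Gamma(\ell)$ with the following properties.
\begin{itemize}
\item $|V|>\lambda^\ell$.
\item Distinct finite sequences $(v_1,\ldots,v_n)$ of elements of $V$ give distinct elements $\f(v_1\cdots v_n)$.
\item The subgroup $\langle\f(V)\rangle$ has infinite index in $\f(A)$.
\end{itemize}
We then say that $(V,\ell)$ is a \emph{witness} for $\f$.
\end{definition}

\begin{theorem}\label{thm:structure}
Suppose that a finitely generated group $\Gamma$ has a free $\lambda$-rich virtual homomorphism. Then $\Gamma$ has a residually finite torsion quotient $G$ such that, for the generating set inherited from $\Gamma$, we have $|B_G(n)|\ge\lambda^n$ for all $n$, and every probability measure on $G$ that satisfies~\eqref{eq:moment} is Liouville.
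\end{theorem}

To deduce Theorem~\ref{thm:main}, it suffices to check that the identity map of the free group on $a,b$ is $\lambda$-rich for every $\lambda\in(1,3)$. For $n\ge3$, at least $3^{n-3}$ reduced words of length $n$ begin and end with $b$. Among them there is a set $Y$ with $|Y|\ge3^{n-3}/(2n+1)$ on which the exponent sum of $a$ is constant. Let $Y'$ be obtained from $Y$ by exchanging $a$ and $a^{-1}$, and put $V=YY'$ and $\ell=2n$. Concatenations of words of $V$ are reduced, and $|V|=|Y|^2>\lambda^\ell$ for large $n$. The exponent sum of $a$ vanishes on $V$, so $\langle V\rangle$ has infinite index.

The function $\Phi$ comes from a recurrence criterion for symmetric random walks on $\Z$ (Lemma~\ref{lem:Z}); a squared logarithm also occurs in the growth estimates of~\cite{Ers04}. Our argument does not apply to substantially heavier tails, which leaves the following problem.

\begin{question}
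Given $\alpha\in(0,1)$, does every finitely generated group of exponential growth carry a non-Liouville measure $\mu$ with $\sum_g|g|^\alpha\mu(g)<\infty$?
\end{question}

\subsection{An outline of the proof of Theorem~\ref{thm:structure}}

The group $G$ is the limit of a sequence of quotients of $\Gamma$. Each quotient must remove the entropy of a large family of random walks, while costing almost nothing in growth rate.

The step that preserves the growth shares a trade-off with the work of Mendel and Naor~\cite{MN13} on ultrametric subsets of metric spaces. They sparsify a tree by keeping, at a small proportion of its levels, only one designated child of each vertex. This separates the surviving branches from each other, and it lowers the exponent that measures the size of the tree by an arbitrarily small amount. We sparsify the tree of all sequences of elements of a witness $V$. Our designated children steer each branch back into a prescribed subgroup of finite index. One further forced step then separates the branches, by moving the lamplighter in a lamplighter group to a lamp that has not been used. Our trees are regular, so counting suffices where~\cite{MN13} uses an iterated H\"older argument. We use the terminology of that paper, but none of its theorems.

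A designated child depends on the path that leads to it, whereas the next step of a random walk does not. We exploit this difference by working with lamplighter groups over the infinite dihedral group. The branches of the sparsified tree advance at a steady rate. A random walk whose short steps matter at all will keep reversing the direction of the lamplighter. Its lamplighter is therefore recurrent, and the lamps record little information. Finally, a lamplighter group is a limit of virtually free groups, and a compactness argument lets us stop at one of these and start again.

Several other ingredients have precedents. The relation between recurrence and the boundaries of lamplighter groups is from~\cite{KV83}, and it underlies~\cite{BE17}. Nekrashevych~\cite{Nek18} obtains torsion groups by forcing dihedral orbits to turn back. Olshanskii and Osin~\cite{OO08} build residually finite torsion groups by repeatedly passing to virtual free quotients. Limits of virtually free groups are used to produce amenable groups in~\cite{OOS09}, and amenable groups of nearly free growth rate appear in~\cite{AGG05}. Upper semicontinuity of entropy is used in~\cite{AAV13}, and a separate treatment of the long steps of a walk is used in~\cite{CFFT22}.

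The proof is presented from the top down. Sections~\ref{sec:reduction}, \ref{sec:free} and~\ref{sec:intermediate} reduce it to Lemmas~\ref{lem:reflections} and~\ref{lem:entropy}, which are proved in the last two sections.

\subsection{Further consequences}

\subsubsection{Quotients of large groups}
Suppose that a subgroup of finite index in a finitely generated group $\Gamma$ maps onto the free group on $a,b$. Preimages of $a$ and $bab^{-1}$ form a witness for some $\lambda>1$. Hence every such $\Gamma$ has a quotient of exponential growth on which all measures of finite first moment are Liouville.

\subsubsection{Speed}
Karlsson and Ledrappier~\cite{KL07} proved that, on a group with a proper left-invariant metric, the linear drift of a nondegenerate Liouville measure $\mu$ of finite first moment equals the $\mu$-integral of a homomorphism to $\mathbb R$. Apply this to the torsion group $\langle\supp\mu\rangle\subseteq G$, with the metric induced by $G$. It follows that in the group of Theorem~\ref{thm:main} every random walk of finite first moment has zero speed.

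\section{Reduction to a single step}\label{sec:reduction}

From now on $\Gamma$ and $\lambda$ are fixed, and $B(n)=B_\Gamma(n)$. For a virtual homomorphism $\f$ with domain $A$ and kernel $K$, let $N(\f)$ be the largest normal subgroup of $\Gamma$ contained in $K$. A \emph{transversal} for $A$ is a set $T$ of representatives of the cosets $Ax$. Since $K$ is normal in $A$,
\begin{equation}\label{eq:core}
N(\f)=\bigcap_{x\in T}x^{-1}Kx.
\end{equation}
In particular, the coset $N(\f)g$ is determined by the cosets $Kxg$, $x\in T$.

For $M\in\N$, let $\M_M$ be the set of probability measures $\mu$ on $\Gamma$ with $\sum_g\Phi(|g|)\mu(g)\le M$. Such measures satisfy
\begin{equation}\label{eq:tail}
\forall L\in\N,\qquad\mu(\Gamma\setminus B(L))\le\frac{M}{\Phi(L)}.
\end{equation}
By~\eqref{eq:tail} and Fatou's lemma, $\M_M$ is a compact subset of $\ell_1(\Gamma)$.

\begin{definition}[Entropy of the short steps]
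Let $\xi_1,\xi_2,\ldots$ be independent elements of $\Gamma$ with law $\mu$, and put $X_n=\xi_1\cdots\xi_n$. Given $L\in\N$, call the step $\xi_i$ \emph{long} if $|\xi_i|>L$, and \emph{short} otherwise. Set $J_i=\xi_i$ if the step is long and $J_i=*$ if it is short, and let $\J_L$ be the $\sigma$-algebra generated by $J_1,J_2,\ldots$. For a normal subgroup $N$ of $\Gamma$ define
$$
h_L(\mu,N)=\lim_{n\to\infty}\frac{H(NX_n\mid\J_L)}{n}=\inf_{n\ge1}\frac{H(NX_n\mid\J_L)}{n},
$$
where $H(\cdot\mid\cdot)$ is conditional Shannon entropy.
\end{definition}

Given $\J_L$, the element $X_n$ takes at most $|B(L)|^n$ values, so these entropies are finite. They are subadditive in $n$, which justifies the definition. If $L\le L'$ then $\J_{L'}\subseteq\J_L$, and therefore $h_L\le h_{L'}$. Also, $h_L(\mu,N)$ cannot increase when $N$ is enlarged.

\begin{lemma}\label{lem:criterion}
If $h_L(\mu,N)=0$ for all $L$, then the image of $\mu$ in $\Gamma/N$ is Liouville.
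\end{lemma}

\begin{proof}
This is a conditional version of the usual proof of the entropy criterion~\cite{KV83}. Bars denote images in $\Gamma/N$. Fix $x,y\in\supp\mu$ and $L\ge|x|,|y|$, and write $H_n=H(\bar X_n\mid\J_L)$. Since $H(\bar X_n\mid\xi_1,\J_L)=H_{n-1}$, the difference $H_n-H_{n-1}$ is the mutual information of $\xi_1$ and $\bar X_n$ given $\J_L$. Let $\beta$ be the law of $\bar\xi_1$ conditioned on $|\xi_1|\le L$, and let $\nu_n$ be the conditional law of $\bar\xi_2\cdots\bar\xi_n$ given $J_2,\ldots,J_n$. By Pinsker's inequality,
$$
H_n-H_{n-1}\ge\frac12\sum_{z\in B(L)}\mu(z)\,\E\|\bar z\nu_n-\beta*\nu_n\|_1^2.
$$
As $H_n=o(n)$, the left side tends to $0$ along a subsequence. Along this subsequence we have $\E\|\bar x\nu_n-\bar y\nu_n\|_1\to0$. Since $\E\nu_n=\bar\mu^{*(n-1)}$, it follows that
$$
\liminf_{n\to\infty}\|\bar x\bar\mu^{*n}-\bar y\bar\mu^{*n}\|_1=0.
$$
Thus every bounded harmonic function $f$ satisfies $f(g\bar x)=f(g\bar y)$ for all $g$. Averaging over $y$ with respect to $\mu$ gives $f(g\bar x)=f(g)$, as required.
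\end{proof}

\begin{lemma}\label{lem:compact}
Let $N$ be the union of normal subgroups $N_1\subseteq N_2\subseteq\cdots$ of $\Gamma$. Suppose that $h_L(\mu,N)<\delta$ for all $\mu\in\M_M$. Then for all large enough $R$ we have $h_L(\mu,N_R)<\delta$ for all $\mu\in\M_M$.
\end{lemma}

\begin{proof}
Write $H(N_RX_n\mid\J_L)$ as a sum over the values $j$ of $(J_1,\ldots,J_n)$. The term corresponding to $j$ involves only finitely many values of $X_n$. It is a continuous function of $\mu$, and for large $R$ it equals the corresponding term of $H(NX_n\mid\J_L)$. It is also bounded by $n\log|B(L)|$ times the probability of $j$. Consequently $H(N_RX_n\mid\J_L)$ is continuous on $\M_M$, and it converges to $H(NX_n\mid\J_L)$ as $R\to\infty$. Taking the infimum over $n$, we see that the sets $\{\mu\in\M_M:\ h_L(\mu,N_R)<\delta\}$ form an increasing open cover of the compact set $\M_M$.
\end{proof}

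\begin{definition}[Improvement]\label{def:improve}
Let $\f,\f'$ be virtual homomorphisms of $\Gamma$ with domains $A,A'$, and let $M\in\N$. We say that $\f'$ is an \emph{$M$-improvement} of $\f$ if the following conditions hold.
\begin{enumerate}
\item[(a)] $\ker\f\subseteq\ker\f'\subseteq A'\subseteq A$.
\item[(b)] Every $g\in B(M)\setminus N(\f)$ has a conjugate outside $A'$.
\item[(c)] Every $g\in B(M)$ has finite order in $\Gamma/N(\f')$.
\item[(d)] $h_M(\mu,N(\f'))<1/M$ for all $\mu\in\M_M$.
\end{enumerate}
\end{definition}

The following lemma is the inductive step of the construction.

\begin{lemma}\label{lem:step}
For every $M\in\N$, every free $\lambda$-rich virtual homomorphism of $\Gamma$ has a free $\lambda$-rich $M$-improvement.
\end{lemma}

We prove Lemma~\ref{lem:step} in Section~\ref{sec:free}. Let us first see why it suffices.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
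Start with the given virtual homomorphism $\f_1$, and let $\f_{j+1}$ be a free $\lambda$-rich $j$-improvement of $\f_j$. Denote the domain of $\f_j$ by $A_j$. The subgroups $N(\f_j)$ increase by (a). Let $N$ be their union, and put $G=\Gamma/N$ and $G_j=\Gamma/N(\f_j)$.

If $(V,\ell)$ is a witness for $\f_j$, then the products of $n$ elements of $V$ are distinct in $G_j$. Hence
$$
|B_{G_j}(n)|^\ell\ge|B_{G_j}(n\ell)|\ge|V|^n\ge\lambda^{n\ell}.
$$
For fixed $n$ we have $|B_G(n)|=|B_{G_j}(n)|$ when $j$ is large, so $|B_G(n)|\ge\lambda^n$.

The group $G$ is a torsion group by (c). By (a), $N$ is contained in every $A_j$, so $G$ acts on the finite set of cosets of $A_j$. If $g\notin N$ and $j\ge|g|$, then by (b) the element $g$ acts nontrivially on the cosets of $A_{j+1}$. Thus $G$ is residually finite.

Finally, take a measure on $G$ that satisfies~\eqref{eq:moment}, and lift it to a measure $\mu$ on $\Gamma$ by choosing a shortest preimage of each element. Then $\mu\in\M_j$ for all large $j$. For fixed $L$ and large $j$, condition (d) gives
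$$
h_L(\mu,N)\le h_j(\mu,N(\f_{j+1}))<\frac1j.
$$
The measure is therefore Liouville by Lemma~\ref{lem:criterion}.
\end{proof}

\section{Sparsified trees}

Given a finite set $V\subseteq\Gamma$, the finite sequences of elements of $V$ form a rooted tree, in which the children of a sequence are obtained by appending one term. The \emph{value} of the vertex $(v_1,\ldots,v_n)$ is the product $v_1\cdots v_n$.

\begin{definition}[Sparsified tree]
A \emph{$(k,r)$-sparsified tree} is a subtree of depth $k+r$, containing the root, in which each vertex of depth less than $k$ keeps all of its children, and each vertex of depth $k,\ldots,k+r-1$ keeps a single \emph{designated} child. Such a tree has $|V|^k$ leaves.
\end{definition}

\begin{lemma}\label{lem:sparse}
Suppose that $|V|>\lambda^\ell$. Let $A_0$ be a subgroup of finite index in $\Gamma$, and let $c\ge0$. Then there are $k,r\in\N$ and a $(k,r)$-sparsified tree, all of whose leaves have values in $A_0$, such that
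\begin{equation}\label{eq:sparse}
|V|^k>\lambda^{(k+r)\ell+c}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a homomorphism from $\Gamma$ to a finite group $P$ whose kernel lies in $A_0$. Let $P_n\subseteq P$ be the set of images of the values of the vertices of depth $n$, so that $P_nP_{n'}=P_{n+n'}$. The set $P_{|P|}$ contains the identity. Hence the sets $P_{j|P|}$ increase with $j$, and they stabilize from some $r=j|P|$ on. The set $P_r$ is closed under multiplication, so it is a subgroup, and $P_k=P_r$ for every positive multiple $k$ of $r$.

For such $k$, each vertex of depth $k$ has a descendant of depth $k+r$ whose value is trivial in $P$. Designate the children on the path to one such descendant. Since $r$ does not depend on $k$, inequality~\eqref{eq:sparse} holds when $k$ is large.
\end{proof}

\begin{lemma}\label{lem:inherit}
Let $\f$ be a $\lambda$-rich virtual homomorphism with domain $A$. Then the restriction of $\f$ to any subgroup $A_0$ of finite index in $A$ is $\lambda$-rich. So is any homomorphism on $A$ through which $\f$ factors.
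\end{lemma}

\begin{proof}
Let $(V,\ell)$ be a witness for $\f$. It is also a witness for any homomorphism through which $\f$ factors. For the restriction, apply Lemma~\ref{lem:sparse} with $c=0$, and let $U$ be the set of values of the leaves. All leaves have the same depth, so distinct sequences of leaves concatenate to distinct sequences of elements of $V$. Moreover, $\langle\f(U)\rangle\subseteq\langle\f(V)\rangle$ has infinite index in $\f(A)$, and hence in $\f(A_0)$. Thus $(U,(k+r)\ell)$ is a witness for the restriction.
\end{proof}

\section{From lamplighter groups to free groups: proof of Lemma~\ref{lem:step}}\label{sec:free}

Let $D_\infty$ be the group of isometries of $\Z$, generated by $t(i)=i+1$ and $\sigma(i)=-i$. For a finite group $Q$ write
$$
\W(Q)=\Big(\bigoplus_{i\in\Z}Q\Big)\rtimes D_\infty,
$$
where $D_\infty$ permutes the summands, which we call \emph{lamps}. We identify $Q$ with the lamp at $0$. It commutes with $\sigma$, and the lamp at $i$ is $t^iQt^{-i}$. An element of $\W(Q)$ is called a \emph{reflection} if its image in $D_\infty$ reverses the orientation of $\Z$. The square of a reflection lies in $\bigoplus_\Z Q$, so reflections have finite order.

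\begin{lemma}\label{lem:intermediate}
Let $\f$ be a free $\lambda$-rich virtual homomorphism of $\Gamma$, and let $M\in\N$. Then $\f$ has a $\lambda$-rich $M$-improvement $\rho:A'\to\W(Q)$ for some finite group $Q$.
\end{lemma}

The proof of Lemma~\ref{lem:intermediate} is given in Section~\ref{sec:intermediate}.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $\rho:A'\to\W(Q)$ be given by Lemma~\ref{lem:intermediate}. For $R\in\N$, consider the quotient of the free product $Q*\langle t\rangle$ by the relations
$$
[q,t^iq't^{-i}]=1\qquad(q,q'\in Q,\ 1\le|i|\le R).
$$
This is an HNN extension of the finite group $Q^{\{0,\ldots,R\}}$, with stable letter $t$. It is therefore virtually free~\cite[II.2.6]{Ser80}. It has an involutive automorphism $\sigma$ that fixes $Q$ pointwise and inverts $t$. Let $\W_R$ be the corresponding semidirect product with $\Z/2\Z$. Then $\W_R$ is virtually free, and $\W(Q)$ is the direct limit of the natural surjections $\W_1\to\W_2\to\cdots$.

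Since $\ker\f\subseteq\ker\rho$, the homomorphism $\rho$ factors through the free group $\f(A')$. Lift the resulting homomorphism $\f(A')\to\W(Q)$ to $\W_1$. By composition we obtain homomorphisms $\rho_R:A'\to\W_R$. Their kernels contain $\ker\f$ and increase to $\ker\rho$. By~\eqref{eq:core}, the subgroups $N(\rho_R)$ increase to $N(\rho)$.

Each $\rho_R$ satisfies (a) and (b) of Definition~\ref{def:improve}. For large $R$ it satisfies (c), because $B(M)$ is finite, and it satisfies (d) by Lemma~\ref{lem:compact}. Fix such an $R$, and let $\f'$ be the restriction of $\rho_R$ to the preimage of a free subgroup of finite index in $\W_R$. This does not change the kernel, so $\f'$ is a free $M$-improvement of $\f$. It is $\lambda$-rich by the two assertions of Lemma~\ref{lem:inherit}.
\end{proof}

\section{An intermediate quotient: proof of Lemma~\ref{lem:intermediate}}\label{sec:intermediate}

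We need two ingredients. The first creates reflections without destroying richness.

\begin{lemma}\label{lem:reflections}
Let $\f$ be a free $\lambda$-rich virtual homomorphism with image $F$, and let $E\subseteq F\setminus\{1\}$ be finite. Then there are a subgroup $F'$ of finite index in $F$, a finite group $Q$, and a homomorphism $\psi:F'\to\W(Q)$ with the following properties.
\begin{itemize}
\item $F'\cap E=\emptyset$.
\item Every conjugate in $F$ of an element of $E$ has a power that lies in $F'$ and is mapped by $\psi$ to a reflection.
\item The virtual homomorphism $\psi\circ\f$, with domain $\f^{-1}(F')$, is $\lambda$-rich.
\end{itemize}
\end{lemma}

The second shows that a single reflection suffices to remove the entropy of the short steps.

\begin{lemma}\label{lem:entropy}
Let $\rho:A'\to\W(Q)$ be a virtual homomorphism of $\Gamma$ with kernel $K'$. Let $\mu\in\M_M$ and $z\in\Gamma$, and write $\Lambda=\langle\supp\mu\rangle$. If $\rho(A'\cap z\Lambda z^{-1})$ contains a reflection, then for every $L\in\N$ we have $H(K'zX_n\mid\J_L)=o(n)$.
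\end{lemma}

These lemmas are proved in Sections~\ref{sec:reflections} and~\ref{sec:entropy}, respectively. Below we use the following terminology. If there are $\nu$ long steps among $\xi_1,\ldots,\xi_n$, they divide the remaining steps into $\nu+1$ \emph{runs} of consecutive short steps, some of which may be empty.

\begin{proof}[Proof of Lemma~\ref{lem:intermediate}]
Let $A,K,F$ be the domain, kernel and image of $\f$. Let $T$ be a transversal for $A$, and put $m=|T|$. Choose an integer $L\ge M$ such that
\begin{equation}\label{eq:L}
\frac{Mm\log m}{\Phi(L)}<\frac1M.
\end{equation}
For $\Sigma\subseteq B(L)$ and $y\in\Gamma$ write
$$
F(\Sigma,y)=\f\big(A\cap y\langle\Sigma\rangle y^{-1}\big).
$$
If $a\in A$, then $F(\Sigma,ay)$ is conjugate to $F(\Sigma,y)$ in $F$. There are thus only finitely many conjugacy classes of such subgroups, and we can choose a finite set $E\subseteq F\setminus\{1\}$ such that
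\begin{equation}\label{eq:E}
F(\Sigma,y)\ne\{1\}\ \implies\ F(\Sigma,y)\text{ contains a conjugate of an element of }E.
\end{equation}
For each $g\in B(M)\setminus N(\f)$, choose a conjugate $g'\notin K$ of $g$, and if $g'\in A$ then add $\f(g')$ to $E$.

Apply Lemma~\ref{lem:reflections}, and put $A'=\f^{-1}(F')$, $\rho=\psi\circ\f$ and $K'=\ker\rho$. Then $\rho$ is $\lambda$-rich and satisfies condition (a) of Definition~\ref{def:improve}. Condition (b) holds because $F'\cap E=\emptyset$. Fix a transversal $T'$ for $A'$.

To check (c), take $g\in B(M)$ and $z\in T'$. If $F(\{g\},z)$ is trivial, then a nonzero power of $zgz^{-1}$ lies in $K\subseteq K'$. Otherwise, by~\eqref{eq:E}, some power of $zgz^{-1}$ lies in $A'$ and is mapped to a reflection. Reflections have finite order, so again a nonzero power lies in $K'$. By~\eqref{eq:core}, a nonzero power of $g$ lies in $N(\rho)$.

It remains to check (d). Fix $\mu\in\M_M$, and write $\Lambda=\langle\supp\mu\rangle$ and $\Sigma=B(L)\cap\supp\mu$. Call $x\in T$ \emph{quiet} if $F(\Sigma,y)=\{1\}$ for all $y\in x\Lambda$.

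Suppose that $x$ is quiet and $y\in x\Lambda$. If $u,u'\in\langle\Sigma\rangle$ and $Ayu=Ayu'$, then $yu(yu')^{-1}$ belongs to $A\cap y\langle\Sigma\rangle y^{-1}\subseteq K$, so $Kyu=Kyu'$. Hence there are at most $m$ cosets $Kyu$ with $u\in\langle\Sigma\rangle$. Given the value of $KxX_i$ at the beginning of a run, there are therefore at most $m$ possibilities for its value at the end of that run. The long steps are determined by $\J_L$, so~\eqref{eq:tail} yields
\begin{equation}\label{eq:quiet}
H(KxX_n\mid\J_L)\le\Big(1+\frac{nM}{\Phi(L)}\Big)\log m.
\end{equation}

Suppose instead that $x$ is not quiet, and let $z\in Ax$. Then $F(\Sigma,y)\ne\{1\}$ for some $y\in z\Lambda$. Since $y\langle\Sigma\rangle y^{-1}\subseteq z\Lambda z^{-1}$, it follows from~\eqref{eq:E} that $\f(A\cap z\Lambda z^{-1})$ contains a conjugate of an element of $E$. Hence $\rho(A'\cap z\Lambda z^{-1})$ contains a reflection, and Lemma~\ref{lem:entropy} gives
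\begin{equation}\label{eq:loud}
H(K'zX_n\mid\J_L)=o(n).
\end{equation}

The coset $N(\rho)X_n$ is determined by the cosets $K'zX_n$, $z\in T'$. Write $z=ax$ with $a\in A$ and $x\in T$. Since $aK=Ka\subseteq K'a$, the coset $K'zX_n$ is a function of $KxX_n$. Thus $N(\rho)X_n$ is determined by at most $m$ random variables that satisfy~\eqref{eq:quiet}, together with at most $|T'|$ random variables that satisfy~\eqref{eq:loud}. We conclude that
\[
h_M(\mu,N(\rho))\le h_L(\mu,N(\rho))\le\frac{Mm\log m}{\Phi(L)}\stackrel{\eqref{eq:L}}{<}\frac1M.\qedhere
\]
\end{proof}

\section{Reflections that spare a sparsified tree: proof of Lemma~\ref{lem:reflections}}\label{sec:reflections}

We use the following classical facts about a finitely generated free group $F$; see~\cite{LS77}.
\begin{itemize}
\item $F$ is residually finite, its subgroups are free, and a subgroup of index $j$ has rank $1+j(\rk F-1)$.
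\item (M.~Hall) Every finitely generated subgroup of $F$ is a free factor of a subgroup of finite index.
\item (Kurosh) If $H$ is a free factor of $F$ and $F'$ is a subgroup of $F$, then $H\cap F'$ is a free factor of $F'$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:reflections}]
The group $F$ is finitely generated because $\Gamma$ is. Let $(V,\ell)$ be a witness for $\f$, and put $H=\langle\f(V)\rangle$. This subgroup is nontrivial and has infinite index in $F$. By Hall's theorem, $F$ has a subgroup $F_0=H*C_0$ of finite index, with $C_0\ne\{1\}$. We may assume that $\rk C_0\ge3$. Indeed, the kernel of an epimorphism $F_0\to\Z/3\Z$ that kills $H$ has $H$ as a free factor, with a complement of rank $2\rk H+3\rk C_0-2\ge3$.

We first decide which elements will become reflections. By Hall's theorem, each $e\in E$ belongs to a basis of a subgroup $F_e$ of finite index in $F$. Hence there is a homomorphism $\alpha_e:F_e\to\Z$ with $\alpha_e(e)=1$. Choose a normal subgroup $F_*$ of $F$, of finite index $j$, that is disjoint from $E$ and is contained in $F_0$ and in all the $F_e$. The elements
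\begin{equation}\label{eq:conjugates}
ye^jy^{-1}\qquad(e\in E,\ y\in F)
\end{equation}
lie in $F_*$ and form finitely many conjugacy classes of $F_*$. Each of them is nontrivial in the abelianization of $F_*$, as is seen from the homomorphism $x\mapsto\alpha_e(y^{-1}xy)$. The abelianization is free abelian, so there is a homomorphism $\alpha:F_*\to\Z$ that vanishes on none of them. Choose $s\in\N$ such that $|\alpha|\le2^s$ on these elements, and define
$$
F'=\alpha^{-1}(2^s\Z),\qquad\tau:F'\to\Z/2\Z,\qquad\tau(x)=2^{-s}\alpha(x)\bmod2.
$$
Then $F'$ has finite index in $F$ and $F'\cap E=\emptyset$. If $x$ is one of the elements~\eqref{eq:conjugates}, write $\alpha(x)$ as $2^i$ times an odd number. We have $i\le s$, and the power $x^{2^{s-i}}$ lies in $F'\setminus\ker\tau$. It therefore suffices to construct $\psi$ so that $\psi\circ\f$ is $\lambda$-rich and
\begin{equation}\label{eq:sign}
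\psi(x)\text{ is a reflection}\iff\tau(x)=1.
\end{equation}

Write $F'=H'*C$, where $H'=H\cap F'$. The retraction $F_0\to C_0$ kills $H'$, and it maps $F'$ onto a subgroup of finite index in $C_0$, which has rank at least $3$. Hence $\rk C\ge3$. Choose a basis of $C$. If some basis element lies outside $\ker\tau$, multiply all the other such basis elements by it. In the resulting basis at least two elements, say $c_1$ and $c_2$, lie in $\ker\tau$.

Now we sparsify. Choose $w\in\Gamma$ with $\f(w)=c_1$, and apply Lemma~\ref{lem:sparse} with $A_0=\f^{-1}(\ker\tau)$ and $c=|w|$. Let $U$ be the set of values of the leaves of the resulting $(k,r)$-sparsified tree. Then $|U|=|V|^k$, the map $\f$ is injective on $U$, and $\f(U)\subseteq H'\cap\ker\tau$. Choose a homomorphism $\pi$ from $H'$ to a finite group $Q_0$ that is injective on $\f(U)$. Put $Q=Q_0\times\langle\eta\rangle$, where $\eta$ has order $2$. Define $\psi:H'*C\to\W(Q)$ by
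$$
\psi(x)=\pi(x)\sigma^{\tau(x)}\quad(x\in H'),\qquad\psi(c_1)=t,\qquad\psi(c_2)=\eta,
$$
and by $\psi(x)=\sigma^{\tau(x)}$ for each remaining element $x$ of the basis of $C$. This defines a homomorphism, because $Q$ commutes with $\sigma$, and it satisfies~\eqref{eq:sign}.

We claim that $V'=\{uw:\ u\in U\}$ and $\ell'=(k+r)\ell+|w|$ form a witness for $\rho=\psi\circ\f$. We have $V'\subseteq\f^{-1}(F')\cap B(\ell')$, and $|V'|>\lambda^{\ell'}$ by~\eqref{eq:sparse}. For $u_0,\ldots,u_{n-1}\in U$,
$$
\rho(u_0wu_1w\cdots u_{n-1}w)=\Big(\prod_{i=0}^{n-1}t^i\,\pi(\f(u_i))\,t^{-i}\Big)t^n.
$$
The image of this element in $D_\infty$ determines $n$, and its lamp at $i$ determines $u_i$. Finally, $\langle\rho(V')\rangle$ is contained in $\W(Q_0)$, while the image of $\rho$ contains the elements $t^i\eta t^{-i}$, $i\in\Z$, which lie in distinct cosets of $\W(Q_0)$. So $\langle\rho(V')\rangle$ has infinite index in the image of $\rho$.
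\end{proof}

\section{Recurrence and entropy: proof of Lemma~\ref{lem:entropy}}\label{sec:entropy}

We begin with the recurrence criterion that dictates the choice of $\Phi$.

\begin{lemma}\label{lem:Z}
If $\zeta$ is a symmetric integer-valued random variable with $\E\Phi(|\zeta|)<\infty$, then the random walk on $\Z$ whose steps are distributed as $\zeta$ is recurrent.
\end{lemma}

\begin{proof}
We may assume that $\zeta$ is not almost surely $0$. Put $\chi(\theta)=\E\cos(\theta\zeta)$. For $s\in(0,1)$, the generating function of the return probabilities equals $\frac1\pi\int_0^\pi(1-s\chi(\theta))^{-1}d\theta$. By Fatou's lemma it suffices to show that $\int_0^{1/2}(1-\chi(\theta))^{-1}d\theta=\infty$.

For $k\ge4$, splitting the range of integration at $1/k$ and $1/\sqrt k$ gives
$$
\int_0^{1/2}\frac{1-\cos(k\theta)}{\theta^2\log^2\theta}\,d\theta\le\frac{k}{\log^2k}+\frac{8k}{\log^2k}+\frac{2\sqrt k}{\log^22}=O(\Phi(k)).
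$$
For $0\le k\le3$ the integral is finite as well. Hence the last integral in the Cauchy--Schwarz inequality
$$
\left(\int_0^{1/2}\frac{d\theta}{\theta|\log\theta|}\right)^2\le\int_0^{1/2}\frac{d\theta}{1-\chi(\theta)}\cdot\int_0^{1/2}\frac{1-\chi(\theta)}{\theta^2\log^2\theta}\,d\theta
$$
is finite. The left side is infinite, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Replacing $\rho$ by the homomorphism $g\mapsto\rho(zgz^{-1})$ on $z^{-1}A'z$, we may assume that $z=1$. Fix a transversal $T$ for $A'$ with $1\in T$. Write
$$
X_i=a_iy_i\quad(a_i\in A',\ y_i\in T),\qquad\rho(a_i)=\omega_id_i\quad\Big(\omega_i\in\bigoplus_\Z Q,\ d_i\in D_\infty\Big),
$$
and let $p_i=d_i(0)$ be the position of the lamplighter. The coset $K'X_n$ is determined by $(\omega_n,d_n,y_n)$.

The pair $(y_{i-1},\xi_i)$ determines both $y_i$ and the element $a_{i-1}^{-1}a_i=y_{i-1}\xi_iy_i^{-1}$. The latter is a product of $|\xi_i|$ elements of the finite set $A'\cap TB(1)T^{-1}$. Hence there is $C\in\N$, depending only on $\rho$ and $T$, such that
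\begin{equation}\label{eq:local}
|p_i-p_{i-1}|\le C|\xi_i|,\quad\text{and }\omega_i=\omega_{i-1}\text{ outside }\big[p_{i-1}-C|\xi_i|,\,p_{i-1}+C|\xi_i|\big].
\end{equation}

Our first goal is to prove that
\begin{equation}\label{eq:range}
\E\big|\{p_0,\ldots,p_n\}\big|=o(n).
\end{equation}
Let $A^+$ be the subgroup of index $2$ in $A'$ consisting of the elements that $\rho$ does not map to reflections. A set of permutations of a finite set generates the same semigroup and group. Therefore the Markov chain $A^+X_i$ is irreducible on the $\Lambda$-orbit of the coset $A^+$. By assumption this finite orbit contains the coset $A'\setminus A^+$. So the first time $\kappa$ at which $X_\kappa\in A'\setminus A^+$ has finite expectation. At this time $y_\kappa=1$, and $d_\kappa$ is the isometry $i\mapsto p_\kappa-i$. By~\eqref{eq:local}, the subadditivity of $\Phi$ and Wald's identity,
$$
\E\Phi(|p_\kappa|)\le C\,\E\sum_{i=1}^\kappa\Phi(|\xi_i|)\le CM\,\E\kappa<\infty.
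$$

Restart the walk at time $\kappa$, and repeat. At the successive restarting times we have $y_i=1$, and $d_i$ is a product of independent copies of $d_\kappa$. The product of two such copies is a translation by the difference of two independent copies of $p_\kappa$. This difference is symmetric and has a finite $\Phi$-moment. By Lemma~\ref{lem:Z}, the Markov chain $(d_i,y_i)$ almost surely returns to its initial state. Consequently every state that it can reach is recurrent.

Let $\delta_k$ be the supremum, over the reachable states $(d,y)$, of the probability that the chain started at $(d,y)$ does not return to it within $k$ steps. This probability depends only on $y\in T$, so $\delta_k\to0$. Counting each state at its last visit up to time $n$, we see that the expected number of visited states is at most $\delta_0+\cdots+\delta_n$. This proves~\eqref{eq:range}.

We now estimate the entropy. Take an integer $S\ge L$, and let long steps and runs refer to the threshold $S$. Let $n_0,\ldots,n_\nu$ be the lengths of the runs up to time $n$. These numbers are determined by $\J_S$. If the $j$th run leads from time $i$ to time $i'=i+n_j$, define its \emph{record} to be
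$$
\Big(y_{i'},\ \ d_i^{-1}d_{i'},\ \ \min_{i\le k\le i'}p_k-p_i,\ \ \max_{i\le k\le i'}p_k-p_i\Big).
$$
By~\eqref{eq:local}, the logarithm of the number of possible records of this run is at most
$$
\log\big(2|T|(2CSn_j+1)^3\big)\le\log\big(16|T|C^3S^6\big)+\frac{3n_j}{S},
$$
where we used $2CSn_j+1\le2CS^2(1+n_j/S)$.

Proceeding from one run to the next, we see that $\J_S$ and the records determine the pair $(d,y)$ at both ends of every run. They also determine, for each run, the interval $[\min p_k-CS,\ \max p_k+CS]$. Let $I\subseteq\Z$ be the union of these intervals. By~\eqref{eq:local}, every point of $I$ lies within distance $CS$ of one of $p_0,\ldots,p_n$, so $\E|I|=o(n)$ by~\eqref{eq:range}.

Again by~\eqref{eq:local}, the short steps do not change any lamp outside $I$. The change caused by a long step $\xi_i$ is determined by $\xi_i$ and $(d_{i-1},y_{i-1})$. Therefore $K'X_n$ is determined by $\J_S$, the records, and the restriction of $\omega_n$ to $I$. Since $\J_S\subseteq\J_L$, we obtain
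$$
H(K'X_n\mid\J_L)\le H(K'X_n\mid\J_S)\le(1+\E\nu)\log\big(16|T|C^3S^6\big)+\frac{3n}{S}+\E|I|\log|Q|.
$$
By~\eqref{eq:tail} we have $\E\nu\le nM/\Phi(S)$, and thus
$$
\limsup_{n\to\infty}\frac{H(K'X_n\mid\J_L)}{n}\le\frac{M\log(16|T|C^3S^6)}{\Phi(S)}+\frac3S.
$$
The right side tends to $0$ as $S\to\infty$. This proves Lemma~\ref{lem:entropy}, and with it Theorem~\ref{thm:structure}.
\end{proof}

\end{document}
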